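\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\n}{\nabla}
\newcommand{\pd}{\partial}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
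\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Uniformization of Hermitian Manifolds]{Uniformization of Compact Hermitian Manifolds\\ with Semipositive Griffiths Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C55; Secondary 32M10, 53C12}
\keywords{Griffiths semipositivity, uniformization, Hermitian curvature flow}

\begin{abstract}
We determine which compact complex manifolds admit a Hermitian metric of semipositive Griffiths curvature, in every dimension and with no assumption on the fundamental group. They are exactly the quotients, by lattices of a specified form, of explicit models built from a flag manifold, weighted projective spaces with real weights, and a complex Lie group. This completes the partial structure theorem of Ustinovskiy to a Hermitian analogue of Mok's uniformization theorem. The proof combines the Hermitian Curvature Flow with Cartan's classification of primitive Lie algebras of vector fields.
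\end{abstract}
\maketitle

\section{Introduction \& Background}

Compact K\"ahler manifolds of semipositive bisectional curvature are well understood. Mori~\cite{Mori} and Siu--Yau~\cite{SY} settled the strictly positive case. Building on the splitting theorem of Howard, Smyth and Wu~\cite{HSW}, Mok~\cite{Mok} proved that in general the universal cover is the product of $\C^k$ and a compact Hermitian symmetric space.

For Hermitian metrics the corresponding condition is Griffiths semipositivity of the Chern curvature, and it has many more solutions. They include all compact homogeneous complex manifolds~\cite{DPS} and the diagonal Hopf surfaces~\cite{Yang}. Uniformization results are known for Chern-flat metrics (Boothby~\cite{Boo}), for surfaces (Yang~\cite{Yang}) and for Vaisman metrics (Li~\cite{Li}). For Fano manifolds Ustinovskiy conjectured homogeneity. This follows from the Campana--Peternell conjecture, a proof of which was recently announced by Jiang and Li~\cite{JL}.

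The closest general result is the main theorem of Ustinovskiy~\cite{U3}. It says that, after a small deformation of the metric, the null spaces of the Chern--Ricci form on the universal cover are tangent to the orbits of a complex Lie group $G$, which acts almost freely by holomorphic isometries. It does not identify the orbit space, the action, or the deck group, and so leaves the following question open.

\begin{question}
Which compact complex manifolds admit a Hermitian metric of semipositive Griffiths curvature?
\end{question}

We answer it by a necessary and sufficient condition, in terms of the following manifolds.

\begin{definition}[Models]\label{def:model}
Consider the following data, where each of $S,V,G$ may be a point.
\begin{itemize}
\item A simply connected complex semisimple group $S$ and a parabolic subgroup $P$ with universal cover $\widetilde P$. We denote by $\varpi_1,\dots,\varpi_m$ the characters of $P$ corresponding to the nef generators of $\mathrm{Pic}(S/P)$.
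\item A product $V=V_1\times\dots\times V_r$ of spaces $V_i=\C^{n_i+1}\setminus\{0\}$, $n_i\ge1$, on which $\C^r$ acts by $z_{ij}\mapsto e^{w_{ij}t_i}z_{ij}$ with real weights $w_{ij}>0$.
\item A simply connected complex Lie group $G$ and a holomorphic homomorphism $\varphi$ from $R:=\C^r\times\widetilde P$ to $G$, such that $\varphi(\C^r)$ is central.
\end{itemize}
Let $R$ act on $V\times S\times G$ by $(t,p)\cdot(z,s,\gamma)=(t\cdot z,\,sp^{-1},\,\varphi(t,p)\gamma)$. We call
\[
X=(V\times S\times G)/R
\]
a \emph{model} if the following two conditions hold.
\begin{enumerate}
\item[(M1)] Modulo its kernel, $R$ acts freely and properly.
\item[(M2)] The $\mf p$-module $\mf a:=(\mf s\oplus\mf g)/\{(-y,d\varphi(y)):y\in\mf p\}$ is a quotient of a finite sum of modules $W\otimes\C_\lambda$, where $W$ is a finite-dimensional $\mf s$-module and $\lambda\in\sum_j\R_{\ge0}\varpi_j$.
\end{enumerate}
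The group $G$ acts on $X$ by right multiplication. We also write $G$ for its image in $\mathrm{Aut}(X)$.
\end{definition}

\begin{theorem*}[Theorem~\ref{thm:main}]
A compact connected complex manifold admits a Hermitian metric of semipositive Griffiths curvature if and only if it is biholomorphic to $X/\Gamma$, where $X$ is a model and $\Gamma\subset GK$ acts freely and properly discontinuously, for some compact group $K$ of biholomorphisms of $X$ normalizing $G$.
\end{theorem*}

The group $G$ can be taken to be the one found in~\cite{U3}. Its orbit space is therefore compact and equal to $\prod_i(V_i/\C)\times S/P$. Theorem~\ref{thm:main} also gives a formula for the elements of a finite index subgroup of $\Gamma$. Lattices must remain among the data, since every compact quotient of a complex Lie group by a discrete subgroup is Chern-flat.

The proof has four ingredients.
\begin{enumerate}
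\item[1.] After the Hermitian Curvature Flow the metric is real analytic, and its polarization, in the sense of Calabi~\cite{Ca}, generates a transitive Lie algebra of vector fields. This construction is suggested by the Lie-theoretic form of the flow on homogeneous manifolds~\cite{U2}.
\item[2.] A transverse Calabi--Yau theorem shows that $G$ acts cocompactly. A Hermitian version of the harmonic form argument of~\cite{HSW} then decomposes the orbit space.
\item[3.] Each factor is either homogeneous or Griffiths positive. Here Cartan's classification plays the role that Berger's plays in~\cite{Mok}. The positive factors are identified by the orbifold version of Mori's theorem, due to Li and Zhou~\cite{LZ}.
\item[4.] Unimodularity of $G$ and a vanishing theorem determine the bundle over the orbit space.
\end{enumerate}
We do not use~\cite{JL}. Section~\ref{sec:not} fixes notations, Sections~\ref{sec:lie}--\ref{sec:bundle} develop these ingredients, and Section~\ref{sec:main} contains examples and the main theorem.

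\section{Notations}\label{sec:not}

We write $T_X$ for the holomorphic tangent bundle and $\n$ for Chern connections. Let $E$ be a Hermitian holomorphic bundle with curvature $\Omega$. If $\alpha\in E^*$ is dual to $\eta\in E$, put $\Omega(\xi,\alpha):=\Omega(\xi,\bar\xi,\eta,\bar\eta)$. We call $(\xi,\alpha)$ a \emph{null pair} if this number is zero. A holomorphic section $\alpha$ of $E^*$ satisfies
\begin{equation}\label{eq:levi}
\pd_\xi\pd_{\bar\xi}|\alpha|^2=|\n_\xi\alpha|^2+\Omega(\xi,\alpha).
\end{equation}
Thus $E$ is \emph{Griffiths semipositive}, meaning that $\Omega(\xi,\alpha)\ge0$ always, if and only if the function $H(\alpha)=|\alpha|^2$ is plurisubharmonic on $E^*$. The Levi form of $H$ is definite at $\alpha$ if and only if $\Omega(\xi,\alpha)>0$ for all $\xi\ne0$.

\begin{remark}\label{rem:flat}
We use three standard consequences. Quotients of a semipositive bundle are semipositive. A semipositive bundle with flat determinant is flat. If a quotient of a semipositive bundle is flat in the quotient metric, then the second fundamental form vanishes, so the kernel is a holomorphic orthogonal direct summand and is semipositive.
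\end{remark}

The \emph{torsion-twisted connection} is $\n^T_\xi\eta=\n_\eta\xi+[\xi,\eta]$. Its $(0,1)$-part is $\bar\pd$. The word \emph{parallel}, applied to tensors and subbundles on $X$, refers to $\n^T$.

In Sections~\ref{sec:lie}--\ref{sec:bundle}, $(M,g_0)$ is a compact connected Hermitian manifold of semipositive Griffiths curvature, $X$ is its universal cover, and $\Gamma$ is the deck group. We equip $X$ with $g=g(t)$, the solution at a small time $t>0$ of the Hermitian Curvature Flow of~\cite{U1} starting from $g_0$. Let $\rho$ be its Chern--Ricci form, and let $\mf h_x$ be the complex span of the holonomy algebra of $\n^T$ at $x$.

\begin{theorem}[{Ustinovskiy \cite[Theorems 5.1, 5.2]{U1}, \cite[Theorem 5.2 and its proof]{U3}}]\label{thm:U}
The metric $g$ is Griffiths semipositive, and every null pair $(\xi,\alpha)$ at $x$ satisfies $\alpha(\mf h_x\xi)=0$. The parallel vector fields on $X$ form a complex Lie algebra $\mf g$ and span the kernel $\F_G$ of $\rho$. The simply connected group $G$ of $\mf g$ acts on $X$ almost freely, holomorphically, and isometrically for both $g$ and $g_0$.
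\end{theorem}

The statement about null pairs is obtained by the Ambrose--Singer theorem from the form given in those papers: null pairs are preserved by parallel transport and annihilate the curvature of $\n^T$. In holomorphic coordinates the flow is a strictly parabolic quasilinear system with analytic coefficients, so $g$ is real analytic~\cite{Fr}.

For a holomorphic foliation $\F\subset T_X$ we put $Q=T_X/\F$, give it the quotient metric, and denote the curvature form of $\det Q$ by $\rho_\F$. An object is \emph{basic} if it is locally pulled back from the leaf space. A \emph{flag manifold} is a manifold of the form $S/P$.

\section{The Lie Algebra of the Torsion-Twisted Connection}\label{sec:lie}

On a small coordinate ball $U\subset X$ the inverse metric extends to an invertible matrix $g^{i\bar j}(z,\bar w)$, holomorphic in $(z,\bar w)$. Consider the holomorphic vector fields
\[
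v^j_w=\sum_i g^{i\bar j}(\,\cdot\,,\bar w)\,\pd_i,\qquad w\in U.
\]
For fixed $w$ they form a frame, and $\n v^j_w=0$ at the point $w$. So at this point $\n^T_{v^j_w}$ is the Lie derivative along $v_w^j$. We will often use \emph{polarization}: a function holomorphic in $(z,\bar w)$ that vanishes for $z=w$ vanishes identically.

\begin{definition}
Let $\mf l$ be the Lie algebra generated by all the $v^j_w$. For $x\in U$, let $\LL=\LL_x$ be its closure in the Lie algebra of formal vector fields at $x$. The \emph{isotropy algebra} $\LL^0$ consists of the fields in $\LL$ vanishing at $x$. Their linear parts form the \emph{linear isotropy algebra}.
\end{definition}

By the identity theorem, $\LL_x$ depends neither on $U$ nor on the coordinates.

\begin{proposition}\label{prop:hol}
\begin{enumerate}
\item[(a)] A holomorphic section or subbundle of a tensor bundle, or of a parallel subquotient of one, is parallel if and only if it is $\mf l$-invariant.
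\item[(b)] The linear isotropy algebra of $\LL_x$ is $\mf h_x$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Being parallel means being invariant under $v_w^j$ at the point $w$, for all $w$ and $j$. Now polarize.

(b) Reduce the frame bundle to the connected complex group with Lie algebra $\mf h=\mf h_x$. The reduction is holomorphic because $(\n^T)^{0,1}=\bar\pd$. Take a local holomorphic frame $e$ in it, and write $[s,e]=e\,m(s)$. The matrix $m(v^j_w)$ lies in $\mf h$ at $w$, hence everywhere by polarization. The condition that $m(s)$ be $\mf h$-valued is preserved by brackets. If $s(x)=0$, then $-m(s)(x)$ is the linear part of $s$. This gives one inclusion.

For the other, lift $\mf l$ to the frame bundle. By Nagano's theorem~\cite{Na}, the distribution spanned by a Lie algebra of analytic vector fields has an integral manifold through every point. Ours is globally defined and $GL_n$-invariant, and it projects onto $T_X$, so it has constant rank. It contains the horizontal spaces of $\n^T$, so each holonomy bundle lies in a leaf. Its vertical part is the linear isotropy algebra.
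\end{proof}

For a parallel subbundle $\F\subset T_X$, put $\mc K(\F)=\{s\in\LL: s(x)\in\F_x\}$.

\begin{proposition}\label{prop:fol}
\begin{enumerate}
\item[(a)] The map $\F\mapsto\mc K(\F)$ is a bijection from parallel foliations to subalgebras of $\LL$ containing $\LL^0$.
\item[(b)] For a parallel foliation the metric on $Q$ is basic, and $\LL$ projects onto a closed transitive Lie algebra $\LL^\F$ of formal vector fields on the local leaf space.
\item[(c)] A vector of $Q_x$ annihilated by the linear isotropy algebra of $\LL^\F$ extends to a basic, holomorphic, $\mf l$-invariant section of $Q$. Likewise, an invariant subspace extends to a basic holomorphic subbundle.
\item[(d)] Minus the evaluation at $x$ is a Lie algebra homomorphism from $\mc K(\F_G)$ onto $\mf g$, with kernel $\LL^0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $X$ is simply connected, parallel subbundles correspond to the subspaces of $\LL/\LL^0$ invariant under $\LL^0$. The Frobenius tensor of such a subbundle $\F$ is $\mf l$-invariant, hence parallel. If $s,s'\in\mc K(\F)$ agree at $x$ with holomorphic sections $\eta,\eta'$ of $\F$, then $[s-\eta,s'-\eta'](x)=0$, that is,
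\[
[s,s']+[\eta,\eta']=[s,\eta']+[\eta,s']\quad\text{at }x.
\]
The right side lies in $\F_x$, which proves (a). It vanishes when $\eta,\eta'\in\mf g$, which proves (d).

The fields $v^j_w$ preserve $\F$. So the transverse components $g^{a\bar b}(z,\bar w)$ are basic in $z$, and by Hermitian symmetry in $w$. Continuous linear maps of linearly compact spaces have closed images, and (b) follows.

In (c), the vector is fixed by the holonomy, so it extends to a parallel section $\zeta$. The derivative of $\zeta$ along the leaves is an $\mf l$-invariant tensor. It vanishes at $x$, because each $s\in\mc K(\F)$ preserves $\zeta$ and the linear part of its projection annihilates $\zeta_x$. Hence it vanishes everywhere. The same argument applies to subspaces.
\end{proof}

\begin{lemma}\label{lem:null}
Let $\F$ be a parallel foliation.
\begin{enumerate}
\item[(a)] A null pair $(\xi,\alpha)$ of $Q$ satisfies $\alpha(A\xi)=0$ for every $A$ in the linear isotropy algebra of $\LL^\F$.
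\item[(b)] If $Q$ is flat along a complex submanifold $Y\subset U$, then the images of the elements of $\mf l$ in $Q|_Y$ are flat sections.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that a holomorphic section $\alpha$ of $Q^*\subset T_X^*$ along a curve satisfies $\pd_\xi\pd_{\bar\xi}|\alpha|^2=0$ at $x$. By~\eqref{eq:levi} for $T_X$, we have $\n_\xi\alpha=0$, and $(\xi,\alpha)$ is a null pair of $g$. Write $s\in\LL$ as a combination of the $v_x^j$ plus an element $s_0\in\LL^0$. Theorem~\ref{thm:U} and Proposition~\ref{prop:hol}(b) give
\[
\pd_\xi\bigl(\alpha(s)\bigr)=\alpha(\n_\xi s_0)=0.
\]
For (a), extend $\alpha$ to a basic holomorphic form whose Chern derivative in $Q^*$ vanishes at $x$, and take $s\in\mc K(\F)$. For (b), let $\alpha$ run through a flat frame of $Q^*|_Y$.
\end{proof}

\section{Transverse Heat Flow}\label{sec:heat}

Let $\Lambda$ be a group of holomorphic isometries of $X$ that preserves a parallel foliation $\F$ of codimension $q$. Assume that $\Lambda$ is \emph{cocompact}, meaning that some compact set meets every orbit. In this section \emph{invariant} means basic and $\Lambda$-invariant. Invariant functions attain their extrema, so the maximum principle is available.

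\begin{lemma}\label{lem:heat}
Let $D$ be an invariant second order operator on basic tensors, with positive definite scalar symbol on the local leaf spaces. The equation $\pd_tu=Du+f$ with invariant data has an invariant solution for all $t\ge0$. If $D$ acts on real functions, $D1=0$, and $f$ is independent of $t$, then $u-ct$ converges smoothly for some constant $c$, and the limit solves $Du+f=c$.
\end{lemma}
\begin{proof}
Using horizontal derivatives and adding the leafwise Laplacian, extend $D$ to a $\Lambda$-invariant elliptic operator on $X$ with scalar symbol. Since $X$ has bounded geometry, there is a unique solution bounded on finite time intervals, and it is $\Lambda$-invariant. In a foliated chart the extension differs from $D$ only by terms containing a leafwise derivative. So the leafwise derivative of $u$ solves a homogeneous linear parabolic system with bounded coefficients and zero initial value, and it vanishes.

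In the scalar case $\pd_tu$ solves the homogeneous equation. By cocompactness and the parabolic Harnack inequality, its oscillation decays exponentially. Interior estimates give the convergence.
\end{proof}

For homologically orientable foliations of compact manifolds the next statement is due to El Kacimi-Alaoui~\cite{EK}. We need it without that hypothesis.

\begin{proposition}\label{prop:CY}
If $\rho_\F$ is transversely positive, then it is the Ricci form of an invariant transverse K\"ahler metric.
\end{proposition}
\begin{proof}
Put $\omega=\rho_\F$ and write the transverse volume form of $g$ as $e^f\omega^q$. Following Yau~\cite{Yau}, we solve
\[
(\omega+\ddb u)^q=e^{tf+c}\omega^q,\qquad 0\le t\le1,
\]
for an invariant function $u$ and a constant $c$. By Lemma~\ref{lem:heat} and Schauder estimates, the linearization $(v,c')\mapsto\Delta v-c'$ is onto in the H\"older completions of the space of invariant functions. This gives openness.

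At the extrema of $u$ we find $|c|\le\sup|f|$. Normalize $\sup u=0$, and cover a connected compact set meeting all $\Lambda$-orbits by finitely many foliated charts. Compactness of quasi-plurisubharmonic functions bounds $u$ in $L^1$ on their transversals. B\l ocki's argument~\cite{Bl}, which takes place in a single ball around a minimum point, turns this into a uniform bound. The Aubin--Yau Laplacian estimate uses only the maximum principle, and the higher order estimates are local. This gives closedness.
\end{proof}

\begin{proposition}\label{prop:harm}
\begin{enumerate}
\item[(a)] The kernel of a closed semipositive $(1,1)$-form with constant $g$-trace is a parallel foliation.
\item[(b)] For every closed invariant real $(1,1)$-form $\omega$ there is an invariant function $u$ such that $\widehat\omega=\omega+\ddb u$ has constant trace. If $\omega$ is semipositive and nonzero, so is $\widehat\omega$. If $\omega$ is transversely positive, so is $\widehat\omega$.
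\end{enumerate}
\end{proposition}
\begin{proof}
Let $\omega=\sqrt{-1}\,a_{k\bar l}\,dz^k\wedge d\bar z^l$ be closed. We have $\n^T_i\pd_k=\Gamma^p_{ki}\pd_p$, where $g^{i\bar j}\Gamma_{ki}^p=-\pd_kg^{p\bar j}$. Therefore
\begin{equation}\label{eq:boch}
\begin{split}
\pd_k\pd_{\bar l}\tr_g\omega
&=g^{i\bar j}\pd_i\pd_{\bar j}a_{k\bar l}+\pd_kg^{i\bar j}\,\pd_{\bar j}a_{i\bar l}+\pd_{\bar l}g^{i\bar j}\,\pd_ia_{k\bar j}+\pd_k\pd_{\bar l}g^{i\bar j}\,a_{i\bar j}\\
&=(\Delta^Ta)_{k\bar l}+A^p_ka_{p\bar l}+\overline{A^p_l}\,a_{k\bar p}+\Omega_{k\bar l}{}^{i\bar j}a_{i\bar j}.
\end{split}
\end{equation}
Here $\Delta^T=\frac12g^{i\bar j}(\n^T_i\n^T_{\bar j}+\n^T_{\bar j}\n^T_i)$, and $A_k^p=\frac12g^{i\bar j}\pd_{\bar j}\Gamma_{ki}^p$ is a tensor. The last term is semipositive whenever $a$ is.

(a) Regard $a(\xi,\bar\xi)$ as a nonnegative function on the total space of $T_X$. By~\eqref{eq:boch} it is a supersolution of the $\n^T$-horizontal Laplacian plus a vector field. By Bony's maximum principle~\cite{Bony}, its zero set is preserved by the flows of horizontal vector fields. So the kernel is parallel. It is integrable because $\omega$ is closed.

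(b) Solve $\pd_tu=\tr_g(\omega+\ddb u)$, $u(0)=0$, by Lemma~\ref{lem:heat}. The form $\omega+\ddb u$ evolves by the right side of~\eqref{eq:boch}. If it starts semipositive it stays so, as one sees at a first null vector of $a+\epsilon e^{Ct}g$ for large $C$. Now let $u$ denote the limit potential. If $\widehat\omega=0$, then $-u$ is plurisubharmonic, hence constant, and $\omega=0$. Finally, $\widehat\omega\ge\omega$ at a minimum of $u$, and $\widehat\omega$ has constant rank by (a).
\end{proof}

\begin{theorem}\label{thm:cocpt}
The group $G$ is unimodular and acts cocompactly on $X$. The group $I$ of holomorphic isometries of $(X,g)$ equals $GK$ for a compact subgroup $K$.
\end{theorem}
\begin{proof}
The Lie group $I$ contains the cocompact lattice $\Gamma$, so it is unimodular. Since $\mf g$ is an ideal of its Lie algebra, $\ad\xi$ has zero real trace on $\mf g$ for all $\xi\in\mf g$. Applying this to $\sqrt{-1}\xi$ shows that the complex trace vanishes too.

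Take $\F=\F_G$ and $\Lambda=\Gamma$. For a basis $\xi_1,\dots,\xi_k$ of $\mf g$, put $\psi=\log|\xi_1\wedge\dots\wedge\xi_k|^2$. This function is basic by unimodularity. Deck transformations change it by constants, so $d\psi$ is bounded. Moreover $\ddb\psi=\rho_\F-\rho$.

We claim that $\rho_\F$ is transversely positive. Otherwise Lemma~\ref{lem:null}(a) and Proposition~\ref{prop:fol}(c) give a nowhere vanishing basic holomorphic section $\zeta$ of $Q$ commuting with $\mf l$. In transverse coordinates with $\zeta=\pd_1$, the metric of $Q$ is independent of the first coordinate. So $\rho_\F(\zeta,\bar\zeta)=0$, and $|\zeta|$ is constant along the horizontal lifts $Z_1,Z_2$ of the real fields defined by $\zeta$ and $\sqrt{-1}\zeta$. These lifts are therefore complete, and
\[
f(t_1+\sqrt{-1}t_2)=\exp(t_1Z_1)\exp(t_2Z_2)x
\]
defines a map $\C\to X$ whose projections to local leaf spaces are integral curves of $\zeta$. The function $\psi\circ f$ has bounded gradient. Its Laplacian is bounded above by a negative constant, since $\rho$ is transversely positive. This contradicts Stokes' theorem on large discs.

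Proposition~\ref{prop:CY} now gives a complete bundle-like metric on $X$ whose transverse Ricci curvature has a positive lower bound. By the transverse Myers theorem~\cite{Heb}, the distances between leaves are bounded. So $G$ is cocompact.

It follows that $I/\overline G$ is compact, so $I=\overline GK$ for a maximal compact subgroup $K$. By Malcev's theorem, a connected Lie subgroup containing a maximal compact subgroup of $I^0$ is closed~\cite[Ch.~XV, XVI]{Ho}. Hence $GK$ is closed and equals $I$.
\end{proof}

\section{Geometry of the Orbit Space}\label{sec:orbit}

Let $B\subset G$ be a maximal connected solvable subgroup, and let $\F_B$ be the parallel foliation by its orbits. Since $G/B$ is compact, $B$ is cocompact on $X$. We can therefore apply Section~\ref{sec:heat}, with $\Lambda=B$, to every parallel foliation containing $\F_B$. All basic objects are then invariant, and basic maps have compact image. A parallel foliation is \emph{maximal} if it is maximal among those different from $T_X$.

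\begin{lemma}\label{lem:nonflat}
Let $\F$ be a parallel foliation with $\F_B\subset\F\ne T_X$. Then $\LL^\F$ has nonzero isotropy algebra, and $\rho_\F\not\equiv0$.
\end{lemma}
\begin{proof}
If $\rho_\F\equiv0$, then $Q$ is flat, and the isotropy algebra is zero by Lemma~\ref{lem:null}(b). Suppose that the isotropy algebra is zero. Then $\LL^\F$ is finite-dimensional, so it consists of global basic sections of $Q$, and it trivializes $Q$. The resulting Maurer--Cartan form integrates to a basic submersion from $X$ to the simply connected complex Lie group of $\LL^\F$. The image is open and compact, but such a group is noncompact.
\end{proof}

\begin{lemma}\label{lem:inter}
The foliation $\F_B$ is a finite intersection of maximal foliations.
\end{lemma}
\begin{proof}
If $\xi\in\mf g$ is null for $\rho_{\F_B}$ at some point, then it normalizes $\mf b$, by Lemma~\ref{lem:null}(a) and Proposition~\ref{prop:fol}(d). Hence $\xi\in\mf b$. So $\rho+\rho_{\F_B}$ has kernel $\F_B$. By Proposition~\ref{prop:harm}, $\F_B$ is the kernel of a closed semipositive form of constant trace.

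We prove the assertion for the kernel $\F\supset\F_B$ of any such form $\omega$, by induction on the codimension. Suppose that $\F\subsetneq\F'\subsetneq T_X$ for a parallel foliation $\F'$. The form $\omega'=\widehat{\rho_{\F'}}$ is semipositive and nonzero, and its kernel contains $\F'$. Let $c>0$ be the largest number with $\omega''=\omega-c\omega'\ge0$. By cocompactness, $\ker\omega''$ is strictly larger than $\F$ at some point, and then everywhere by Proposition~\ref{prop:harm}(a). Now apply the inductive hypothesis to both terms of $\F=\ker\omega'\cap\ker\omega''$.
\end{proof}

We use Cartan's classification in the following form~\cite{Gu}. Consider an infinite-dimensional closed transitive Lie algebra of formal vector fields on $\C^q$ whose isotropy algebra is a maximal subalgebra. In suitable formal coordinates it is the algebra $\mathsf W_q$ of all vector fields, or the algebra $\mathsf K_q$ of contact vector fields ($q\ge3$), or else it preserves a volume form up to constant factors. The last case includes the Hamiltonian algebras.

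The algebras $\mathsf W_q$ and $\mathsf K_q$ are simple, and every proper open subalgebra lies in the isotropy algebra. To see the latter, identify $\mathsf K_q$ with the formal sections of the contact line bundle. In both cases, a field $s$ with $s(0)\ne0$ then acts as $\pd_1$ in suitable coordinates and trivializations. So a power of $\ad s$ maps any given open subspace onto the whole algebra.

\begin{lemma}\label{lem:dich}
Let $\F\supset\F_B$ be maximal. Then one of the following holds.
\begin{enumerate}
\item[(a)] (Finite type) $\dim\LL^\F<\infty$, and $\F$ is defined by an $\LL^\F$-equivariant submersion of $X$ onto a flag manifold.
\item[(b)] (Infinite type) $\LL^\F$ is $\mathsf W_q$ or $\mathsf K_q$.
\end{enumerate}
\end{lemma}
\begin{proof}
The isotropy algebra of $\LL^\F$ is maximal and nonzero, and it contains no nonzero ideal. So it is its own normalizer. Suppose that $\dim\LL^\F<\infty$. Following Tits~\cite{Ti}, send each point of $X$ to its isotropy algebra in a Grassmannian of $\LL^\F$. This is a basic submersion to one orbit of the adjoint group, with kernel $\F$. Its image is open and compact. So the orbit is compact, and it is a flag manifold by Borel's fixed point theorem.

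It remains to exclude a formal transverse volume form $e^fdy$ for which every $s\in\LL^\F$ has constant divergence $c_s$. Apply the equations $s(f)=c_s-\mathrm{div}_{dy}s$ to fields of $\mf l$ that frame $Q$ on a small foliated chart. They show that $f$ converges and extends to the whole chart, where all the equations persist. So the form continues along every path, and gives a basic holomorphic trivialization of $\det Q^*$. The logarithm of its norm is plurisubharmonic and attains its maximum. Hence $\rho_\F\equiv0$, contrary to Lemma~\ref{lem:nonflat}.
\end{proof}

\begin{theorem}\label{thm:dec}
There are maximal foliations $\F_1,\dots,\F_r\supset\F_G$ of infinite type, with normal bundles $Q_i$, and holomorphic submersions $X\xrightarrow{\tau'}N'\to N$ onto flag manifolds, with composition $\tau$, such that the natural maps
\[
T_X/\F_B\to\tau'^*T_{N'}\oplus\bigoplus_iQ_i,\qquad
T_X/\F_G\to\tau^*T_N\oplus\bigoplus_iQ_i
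\]
are isomorphisms. The elements of $\mf l$ project to global vector fields on $N'$ and $N$. The identity component $K^0$ of $K$ preserves each $\F_i$ and the fibration $\tau$.
\end{theorem}
\begin{proof}
Write $\F_B$ as an intersection of distinct maximal foliations. Let $\F_1,\dots,\F_r$ be those of infinite type, with algebras $\LL_i$. Let $\F'$ be the intersection of the others, and put $\LL'=\LL^{\F'}$, a finite-dimensional algebra. The product of the maps in Lemma~\ref{lem:dich}(a) has a compact $\LL'$-orbit as its image. This defines $\tau'\colon X\to N'$, with $\ker d\tau'=\F'$.

We claim that $\LL\to\LL'\times\prod\LL_i$ is onto. If surjectivity first fails at the factor $\LL_i$, then by simplicity $\LL\to\LL_i$ factors through $\LL'\times\prod_{j<i}\LL_j$, hence through a single $\LL_j$. Since $\LL_j$ has only one maximal open subalgebra, $\F_i=\F_j$, a contradiction. The first isomorphism follows.

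If $\F_G\not\subset\F_i$, then the open subalgebra $\mc K(\F_G)$ maps onto $\LL_i$. Its ideal $\LL^0$ then maps to a proper open ideal of $\LL_i$, which is impossible. Hence the image of $\mc K(\F_G)$ in the product has the form $\mf q\times\prod\LL_i^0$, where $\mf q$ contains the parabolic subalgebra defining $N'$. This gives $N'\to N$ and the second isomorphism.

The claim holds for any finite collection of maximal foliations of infinite type, so there are at most $\dim X$ of them. Thus $K^0$ preserves each one. It also preserves $\ker d\tau$, which is the smallest parallel foliation $\F\supset\F_G$ with $\dim\LL^\F<\infty$. The leaves of this foliation are the fibers of $\tau$, since $\tau$ is a complete Riemannian submersion onto a simply connected manifold.
\end{proof}

To identify the factors of infinite type we need two further results.

\begin{theorem}[{Molino and Fedida, see \cite[Ch.~4]{Mol}}]\label{thm:mol}
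Consider the lift of a complete Riemannian foliation to a connected bundle $F$ of transverse unitary frames, or to a covering of one. The leaf closures are the fibers of a locally trivial fibration $F\to\mc W$ over a manifold. For each fiber $Z$ there are a simply connected Lie group $A$, a homomorphism $h\colon\pi_1Z\to A$ with dense image, and an $h$-equivariant fibration $\widetilde Z\to A$ whose fibers are the lifted leaves.
\end{theorem}

\begin{theorem}[{Li--Zhou \cite[Theorem 1.3]{LZ}}]\label{thm:LZ}
A compact complex orbifold with ample orbifold tangent bundle has a finite orbifold covering by a weighted projective space.
\end{theorem}

In the next proof, the passage from a foliation to an orbifold follows an idea of Haefliger and Salem~\cite{HS}. The perturbation in the last step is standard in Sasakian geometry; compare He and Sun~\cite{HeSun}.

\begin{theorem}\label{thm:cone}
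Let $\F$ be one of the $\F_i$, of codimension $q$. Let $\widehat X$ be the universal cover of the complement of the zero section in $\det Q^*$, with the $\C$-action lifting multiplication by $e^t$. Then the lifted foliation of $\widehat X$ is defined by an equivariant holomorphic submersion onto $\C^{q+1}\setminus\{0\}$, where $\C$ acts diagonally with positive real weights. The coordinates can be chosen so that the universal cover of $K^0$ acts unitarily.
\end{theorem}
\begin{proof}
\emph{Step 1: $Q$ has a basic Griffiths positive metric.} For $\mathsf W_q$ the linear isotropy algebra is $\mf{gl}_q$, so the quotient metric is positive by Lemma~\ref{lem:null}(a).

For $\mathsf K_q$, with $q=2k+1$, Proposition~\ref{prop:fol}(c) gives a basic invariant hyperplane bundle $D\subset Q$. It is contact at $x$, hence everywhere. The linear isotropy algebra $\mf{csp}(D)\ltimes\mathrm{Hom}(Q/D,D)$ carries every nonzero vector onto a subspace containing $D$. So $H=|\alpha|^2$ is strictly plurisubharmonic on $Q^*\setminus D^\perp$ over the local leaf spaces. In particular $\rho_\F$ is transversely positive. Since $(Q/D)^{k+1}\cong\det Q$, there is a basic Hermitian form $H_1$ on $Q^*$ whose restriction to $D^\perp\setminus0$ is strictly plurisubharmonic. At points of $D^\perp$, the Levi form of $H_2(\alpha)=\bigl|\alpha|_D\bigr|^2$ is semipositive, and its kernel is the tangent space of $D^\perp$. So for large $C$ the function $H_1+CH_2$ is strictly plurisubharmonic in a conical neighborhood of $D^\perp\setminus0$. By cocompactness, $H+\epsilon(H_1+CH_2)$ defines a positive metric for small $\epsilon>0$.

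\emph{Step 2: the basic cohomology $H^2_b(X)$ is one-dimensional and spanned by $\rho_\F$.} Use the K\"ahler metric of Proposition~\ref{prop:CY}. On $(0,p)$-forms with $p\ge1$, the Hodge Laplacian $\Box$ of the local leaf spaces is the rough Laplacian plus a positive definite term. By Lemma~\ref{lem:heat} and the maximum principle, $\int_0^\infty e^{-t\Box}dt$ inverts it on basic forms. So every $\bar\pd$-closed basic $(0,p)$-form has a basic $\bar\pd$-primitive.

It follows that every real class in $H^2_b(X)$ contains a $(1,1)$-form $\beta$. For the least $c$ with $\widehat\beta+c\,\widehat{\rho_\F}\ge0$, the kernel of this form is a parallel foliation larger than $\F$. So the form is zero, by maximality. It also follows that if $\rho_\F$ had a basic primitive, it would equal $\ddb u$ with $u$ basic. This is impossible at a maximum of $u$.

\emph{Step 3: the leaf space of $\widehat X$ is an orbifold.} Let $F$ be the unitary frame bundle of the metric from Step 1. Its fundamental group is cyclic. By Chevalley's theorem on algebraic connections~\cite{GHV}, its basic cohomology is computed by $\Omega_b(X)\otimes\bigwedge(x_1,x_3,\dots,x_{2q-1})$, where $dx_1$ is cohomologous to $\rho_\F$. Since $H^1_b(X)=0$, Step 2 gives $H^1_b(F)=H^2_b(F)=0$. The same holds for finite covers of $F$.

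Apply Theorem~\ref{thm:mol}. The manifold $\mc W$ is compact, and $H^1(\mc W,\R)$ injects into $H^1_b(F)$. So the cyclic group $\pi_1\mc W$ is finite, and after replacing $F$ by a finite cover we may assume it trivial. In the exact sequence
\[
\pi_2\mc W\xrightarrow{\ \pd\ }\pi_1Z\to\pi_1F\to1
\]
the image of $\pd$ is central. Hence $\pi_1Z$ is abelian and $A=\R^d$.

Every homomorphism $\ell\colon\pi_2\mc W\to\R$ is given by the periods of a closed $2$-form on $\mc W$. The pullback of this form is $d\eta$ for a basic form $\eta$. On $Z$ the form $\eta$ is closed, and since the leaves are dense it comes from a linear form $\eta_0$ on $\R^d$. Stokes' theorem gives $\ell=\eta_0\circ h\circ\pd$. Thus $\pi_2\mc W\otimes\R\to\R^d$ is injective, and the finitely generated group $\Delta=h(\pd\pi_2\mc W)$ is discrete. The quotient $\R^d/\Delta$ has a dense cyclic subgroup, so it is compact.

The preimage of $Z$ in the universal cover $\widetilde F$ fibers over $\R^d/\Delta$, with the leaves as fibers. So all leaves of $\widetilde F$ are closed, and by Theorem~\ref{thm:mol} they form a compact simply connected manifold $\mc W'$. The group $\R\times SU(q)$ acts on $\mc W'$ locally freely and isometrically. Since $\widehat X=(\widetilde F/SU(q))\times\R_{>0}$, the leaf space of $\widehat X$ is the simply connected complex orbifold
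\[
\mc C=[\mc W'/SU(q)]\times\R_{>0}.
\]
The last coordinate is the norm $\nu$ of $\det Q^*$, and $\log\nu$ is plurisubharmonic.

\emph{Step 4: identification of $\mc C$.} The closure of the action of $\sqrt{-1}\R\subset\C$ is a compact torus $\mathbb T$. Approximate the generator of this action by a generator of a circle in $\mathbb T$. The complexified circle acts properly and locally freely on $\mc C$, with quotient a compact simply connected orbifold $\mc Z$. Along $\{\nu=1\}$, the tangent bundle of $\mc Z$ is identified with $\ker\pd\nu\cong Q$, so it inherits the metric of Step 1. The curvature depends continuously on the generator, so it is Griffiths positive if the approximation is close enough. By Theorem~\ref{thm:LZ}, $\mc Z$ is a weighted projective space. Its orbifold Picard group is $\Z$, so the simply connected $\C^*$-bundle $\mc C\to\mc Z$ is $\C^{q+1}\setminus\{0\}$.

The torus $\mathbb T$ and the universal cover of $K^0$ commute with this $\C^*$, so they act by graded polynomial automorphisms. They preserve the norm on $\det Q^*$ induced by $g$, so they lie in a compact group. After a graded change of coordinates this group is unitary and $\mathbb T$ is diagonal. Then $\C$ acts diagonally with real weights. The weights are positive, because $\nu(t\cdot z)=|e^t|\nu(z)$ and the plurisubharmonic function $\log\nu$ is bounded above near the origin.
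\end{proof}

\section{Geometry of the Principal Bundle}\label{sec:bundle}

We first lift vector fields from $N$ to $X$. Consider the kernel $\sum g^{i\bar j}(z,\bar w)\,\pd_{z^i}\otimes\overline{\pd_{w^j}}$ and project its second factor by $d\tau$. By Theorem~\ref{thm:dec} and Hermitian symmetry, the result has the form
\begin{equation}\label{eq:lift}
\sum_a s_a(z)\otimes\overline{\sigma_a(\tau(w))},
\end{equation}
where $(\sigma_a)$ is a basis of $H^0(N,T_N)$. The fields $s_a$ are uniquely determined, so they are defined on all of $X$. Locally they are linear combinations of the $v^j_w$, so they commute with $G$ and preserve each $\F_i$. Setting $z=w$ shows that their projections span $T_N$ everywhere.

Let $\mf k$ be the Lie algebra they generate. It is $K^0$-invariant. It is finite-dimensional by Montel's theorem, because $G$ is cocompact. Its image $\mf s$ in $H^0(N,T_N)$ is transitive, hence semisimple by Borel's fixed point theorem. Write $N=S/P$, with $S$ the simply connected group of $\mf s$. A compact group of automorphisms preserves a Levi subalgebra~\cite{Mos}, so we can fix a $K^0$-equivariant splitting $\mf s\to\mf k$.

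Let $\widehat X_i\to V_i$ be the maps of Theorem~\ref{thm:cone}, and put $V=\prod V_i$ and $R=\C^r\times\widetilde P$. Let $\mc P$ be the universal cover of the fiber product over $X$ of $\widehat X_1,\dots,\widehat X_r$ and $X\times_NS$. Then $\mc P\to X$ is a principal bundle under a quotient of $R$ by a discrete central subgroup. The action of $G$ lifts to $\mc P$ and commutes with $R$.

\begin{proposition}
The natural map $\mc P\to V\times S$ is an $R$-equivariant holomorphic principal $G$-bundle.
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:dec}, the map is a submersion whose kernel is tangent to the $G$-orbits. Add the pullbacks of $g$ and of an $R$-invariant metric on $V\times S$. This gives a metric on $\mc P$ invariant under the cocompact group $R\times G$. So paths have complete horizontal lifts, and the map is a fiber bundle. Since $V\times S$ is $2$-connected, the fibers are connected and simply connected. Hence they are free $G$-orbits.
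\end{proof}

To study $\mc P$ along one factor $V_i$, write $w_0,\dots,w_q$ for its weights, $|w|=\sum w_j$, and $\delta=\sum w_jz_j\pd_j$. Let $U$ be a polydisc with trivial $\C$-action. Denote by $\OO(a)$ the trivial line bundle on $V_i\times U$ with the $\C$-action whose invariant sections are the solutions of $\delta f=af$. Thus $T_{V_i}=\bigoplus_j\OO(w_j)$.

\begin{lemma}\label{lem:eq}
\begin{enumerate}
\item[(a)] If $a<0$, then $\OO(a)$ has no nonzero invariant section. If $-|w|<a<0$, then every equivariant $\OO(a)$-torsor has a unique invariant section.
\item[(b)] An equivariant line bundle with an invariant metric is isomorphic to $\OO(a)$ for some $a\in\R$. If the metric is semipositive on a slice $V_i\times\{u\}$, then $a\ge0$, and for $a=0$ it is flat on that slice.
\item[(c)] An equivariant iterated extension of copies of $\OO(0)$ with an invariant metric is equivariantly trivial.
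\end{enumerate}
\end{lemma}
\begin{proof}
Holomorphic functions on $V_i\times U$ are power series in $z$. The group $H^1(V_i\times U,\OO)$ vanishes for $q\ge2$. For $q=1$ it consists of Laurent series in the monomials $z_0^{-k}z_1^{-l}$ with $k,l\ge1$. So for $a>-|w|$ every invariant class in $H^1(\OO(a))$ is zero. For $a<0$ the operator $\delta-a$ is invertible on holomorphic functions. This proves (a).

In (b), the class of the bundle in $\mathrm{Pic}=H^1(\OO)$ is invariant, hence zero. In a trivialization the generator acts as $\delta-a(z,u)$, and a change of trivialization replaces $a(z,u)$ by $a(0,u)$. The imaginary flow preserves a metric and has relatively compact orbits on the base. So $a(0,u)$ is real, hence constant. A semipositive invariant metric on a slice is $e^{-\psi}$, where $\psi$ is plurisubharmonic and $\psi(t\cdot z)=\psi(z)+2a\,\mathrm{Re}\,t$. If $a\le0$, then $\psi$ is bounded above on every affine line missing the origin. So it is constant, and $a=0$.

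For (c), argue by induction on the rank. The extension class of the last quotient is invariant, so the section $1$ of that quotient lifts. The averages of the lift over longer and longer intervals of the imaginary flow are locally bounded. A limit of them is an invariant lift.
\end{proof}

\begin{proposition}\label{prop:ad}
Let $U$ be a small polydisc in the product of the factors of $V\times S$ other than $V_i$. Then $\ad\mc P$ is equivariantly trivial on $V_i\times U$.
\end{proposition}
\begin{proof}
Lift $U\to N$ to a holomorphic map $\sigma\colon U\to N'$. The map $\tau'$ identifies each fiber of $\mc P/B$ with a fiber of $N'\to N$, since it induces a local isomorphism between these flag manifolds. So the equation $\tau'=\sigma$ defines an equivariant $B$-reduction $\mc P_B$ over $V_i\times U$, and $\ad\mc P/\ad\mc P_B\cong\sigma^*T_{N'/N}$ is equivariantly trivial.

The metric $g$ induces an invariant metric on $\ad\mc P$. By Lie's theorem and Lemma~\ref{lem:eq}(b), $\ad\mc P_B$ is filtered by line bundles $\OO(a(\chi))$, where $\chi$ runs over the adjoint weights of $\mf b$. The numbers $a(\chi)$ sum to zero because $G$ is unimodular. By Lemma~\ref{lem:eq}(c), it suffices to show that none is negative.

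Suppose that one is. Put $\mf u=[\mf b,\mf b]$. Every nonzero weight is a sum of weights of $\mf u/[\mf u,\mf u]$, so one of the latter, say $\chi$, has $a:=a(\chi)<0$. Then $\mf b$ has a quotient that is an extension of the abelian algebra $\mf b/\mf u$ by the line $\C_\chi$. This extension splits because $\chi\ne0$. Hence there is an ideal $\mf b'$ such that $\mf b/\mf b'$ is the Lie algebra of the affine group of the line, with translations of weight $\chi$. The affine line bundle associated with $\mc P_B$ is an equivariant $\OO(a)$-torsor.

The ideal $\mf b'$ spans a parallel foliation. Its normal bundle, pulled back to $\mc P_B$, descends to an equivariant semipositive bundle $E$ on a slice $V_i\times\{u\}$. By Theorem~\ref{thm:dec}, $E$ is filtered by $\OO(a)$, $\OO(0)$, $T_{V_i}/\C\delta$ and a trivial quotient coming from $T_{N'}\oplus\bigoplus_{j\ne i}Q_j$. Therefore $\det E=\OO(a+|w|)$, and $a\ge-|w|$. If equality held, $E$ would be flat. Lemma~\ref{lem:null}(b), applied to a local transversal of $\F_i$ lying under this slice of $\mc P_B$, would give $\dim\LL_i\le\rk E$. But $\LL_i$ is infinite-dimensional.

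So $-|w|<a<0$, and the torsor has an invariant section. This is an equivariant reduction of the affine group to $\C^*$. The kernel $E_1\subset E$ of the map to the trivial quotient is the Atiyah bundle of the principal affine bundle, modulo the generator of the $\C$-action. The reduction makes $\OO(a)$ a direct summand of $E_1$. On the other hand, the quotient $E/E_1$ is flat, since its metric is basic. So $E_1$ is semipositive by Remark~\ref{rem:flat}. This contradicts Lemma~\ref{lem:eq}(b).
\end{proof}

\begin{proposition}\label{prop:triv}
There is an isomorphism $\mc P\cong V\times S\times G$ under which $R$ acts as in Definition~\ref{def:model}. The elements of $K^0$ lift to maps of the form
\begin{equation}\label{eq:std}
(z,s,\gamma)\mapsto(uz,\ \sigma s,\ \theta(\gamma)\gamma_0).
\end{equation}
Here $u\in\prod U(n_i+1)$ commutes with $\C^r$, $\sigma\in S$, $\gamma_0\in G$, and $\theta\in\mathrm{Aut}(G)$ satisfies $\theta\circ\varphi=\varphi$. The triples $(u,\sigma,\theta)$ lie in a compact group.
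\end{proposition}
\begin{proof}
By Proposition~\ref{prop:ad}, the partial holomorphic connections on $\mc P$ along $V_i$ form, over $V_i\times U$, an equivariant torsor under a sum of bundles $\OO(-w_j)$. By Lemma~\ref{lem:eq}(a), exactly one of them is invariant. By uniqueness these glue to a partial connection along $V$, invariant under $R$ and under the universal cover of $K^0$. Its curvature components are invariant sections of bundles $\OO(a)$ with $a<0$, so they vanish. For the same reason the invariant frames of $\ad\mc P$ are flat along $V_i$.

Hence $\mc P=V\times\mc P_0$ for a principal $G$-bundle $\mc P_0\to S$, on which $\C^r$ acts by gauge transformations that are trivial on $\ad\mc P_0$. These are multiplications by central elements. They depend holomorphically on the point of the compact manifold $S/P$, so they are constant.

The fields of $\mf s\subset\mf k$ lift naturally to $\mc P$, commute with $R\times G$, and induce the left translations of $S$. Their components along $\mc P_0$ are independent of $z\in V$, because $\C^r$-invariant holomorphic functions on $V$ are constant. These components define an $R$-invariant flat holomorphic connection on $\mc P_0$. So $\mc P_0=S\times G$, and $R$ acts on the factor $G$ by left translations, through a homomorphism $\varphi$.

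The universal cover of $K^0$ preserves both connections, so it acts factor by factor. On $V$ it is unitary by Theorem~\ref{thm:cone}. On $N$ it normalizes $\mf s$, hence acts through $S$. On $G$ it normalizes the right translations and commutes with the left translations by $\varphi(R)$. This gives~\eqref{eq:std}. Finally, it preserves the metric of $\ad\mc P=V\times S\times\mf g$ and has relatively compact orbits in $V\times S$. So the automorphisms $\theta$ form a bounded group.
\end{proof}

\begin{proposition}\label{prop:M2}
The homomorphism $\varphi$ satisfies \textup{(M2)}.
\end{proposition}
\begin{proof}
The subbundle $\bigcap_i\F_i\subset T_X$ is semipositive along its own leaves, by Remark~\ref{rem:flat}. Pulling it back to $\{z\}\times S\times G$ and dividing by $G$, we obtain a $\widetilde P$-invariant semipositive metric on $S\times\mf a$.

The central subgroup $\pi_1P\subset\widetilde P$ acts trivially on $S$, hence unitarily on $\mf a$. It is dual to the lattice $\bigoplus\Z\varpi_j$, so each of its unitary characters comes from a unique $c=\sum c_j\varpi_j$ with $0\le c_j<1$. Thus
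\[
\mf a=\bigoplus_c\mf e_c\otimes\C_c,
\]
where the $\mf e_c$ are $P$-modules. Let $E_c$ be the corresponding homogeneous bundles on $N$, and put $E=\bigoplus E_c$. It suffices to show that $E$ is globally generated, for then $\mf e_c$ is a quotient of the $\mf s$-module $H^0(N,E_c)$. Let $E'\subset E$ be the homogeneous subbundle generated by global sections, and put $E''=E/E'$.

\emph{Step 1: if $E''\ne0$, then $H^0(N,E'')\ne0$.} The curvature of $E_c$ is bounded below by $-\sum c_j\omega_j$, where $\omega_j$ is a semipositive curvature form of the line bundle of $\varpi_j$. So the summands of $E$ on each Schubert line have degree greater than $-1$. Thus $E$ and $E''$ are globally generated on these lines. In particular $\det E''$ is nef.

Choose the simple roots $\beta$ so that $\mf p$ contains the negative root vectors $f_\beta$, and let $\mf e$ be the fiber of $E''$. By the previous paragraph, $\mf e$ is a quotient, over the Borel subgroup, of a module for the minimal parabolic subgroup of $\beta$. By $\mf{sl}_2$-theory the maps of weight spaces
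\[
f_\beta^k\colon\mf e_\mu\to\mf e_{\mu-k\beta},\qquad k=\langle\mu,\beta^\vee\rangle\ge0,
\]
are onto. Let $v\ne0$ have a maximal weight $\lambda$. If $\langle\lambda,\beta^\vee\rangle$ were negative, taking $\mu=s_\beta\lambda$ would contradict maximality. So $\lambda$ is dominant. Taking $\mu=\lambda+\beta$ gives $f_\beta^{\langle\lambda,\beta^\vee\rangle+1}v=0$. These are the defining relations, over the Borel subalgebra, of the irreducible $\mf s$-module with highest weight $\lambda$. So this module maps nontrivially to $\mf e$, and $H^0(N,E'')\ne0$ by Frobenius reciprocity.

\emph{Step 2: $H^0(N,E)\to H^0(N,E'')$ is onto.} Since $G$ is unimodular, $\det\mf a=\det(\mf s/\mf p)$. Hence the line bundle
\[
L:=-K_N-\det E'=\det E''+\sum_c\rk(E_c)\,c
\]
is nef. Write $L=\pi^*L_0$, where $\pi\colon N\to N_0$ is a projection of flag manifolds and $L_0$ is ample. On the fibers of $\pi$, both $\det E''$ and all the classes $c$ that occur are trivial. So on each fiber $E$ is semipositive and $E''$ is flat, and $E\to E''$ splits by Remark~\ref{rem:flat}. By homogeneity, the sequence
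\[
0\to\pi_*E'\to\pi_*E\to\pi_*E''\to0
\]
is exact.

It remains to see that $H^1(N_0,\pi_*E')=0$, and we may assume $E'\neq 0$. Koll\'ar's theorem~\cite[Theorem 2.1]{Ko}, applied to a cyclic cover, says that $H^1(N_0,f_*(K_Y\otimes A)\otimes L_0)=0$ whenever $Y$ is a projective manifold, $f\colon Y\to N_0$ is surjective, and $A$ is semiample. Let $Y$ be the bundle of rank one quotients of $E'$. Then $\OO_Y(1)$ is globally generated, $f_*\OO_Y(1)=\pi_*E'$, and
\[
\OO_Y(1)=K_Y\otimes\OO_Y(\rk E'+1)\otimes f^*L_0.
\]
This proves Step 2.

The map in Step 2 is zero by the definition of $E'$. So $H^0(N,E'')=0$, and $E''=0$ by Step 1.
\end{proof}

\section{Classification of Manifolds with Semipositive Griffiths Curvature}\label{sec:main}

We begin with some examples of models.

\begin{example}
Flag manifolds are the models with $r=0$ and $G$ trivial, and simply connected complex Lie groups are those with $r=0$ and $S$ trivial. Now let $S$ be trivial and $G=\C$. For $r=1$ and $\varphi=\mathrm{id}$ we get $\C^{n_1+1}\setminus\{0\}$, whose quotients include the diagonal Hopf manifolds. For $r=2$ and $\varphi(t)=t_1+\kappa t_2$ with $\kappa\notin\R$, we get the Calabi--Eckmann manifolds and some of their Loeb--Nicolau deformations~\cite{LN}.
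\end{example}

\begin{example}[Nonintegral characters]
Take $A\in SL_3(\Z)$ with eigenvalues $0<\epsilon_0<1<\epsilon_1<\epsilon_2$, such as the companion matrix of $x^3-6x^2+9x-1$. Write their logarithms as $t_0(-2,a,2-a)$, so that $0<a<1$. Let $G=\C\ltimes\C^3$, where $\C$ acts with weights $-2,a,2-a$. Let $S=SL_2(\C)$, let $P$ be a Borel subgroup, and let $r=0$. Define $\varphi$ by identifying $\widetilde P$ with the subgroup $\C\ltimes\C$ of weight $-2$. Then
\[
\mf a=\mf{sl}_2\oplus\C_{a\varpi}\oplus\C_{(2-a)\varpi},
\]
so $X\cong SL_2(\C)\times\C^2$ is a model. The subgroup $\R\ltimes\C^3$ acts freely and properly on $X$ with quotient $SU(2)$, and it contains $\Gamma=\Z\ltimes_A\Z[\sqrt{-1}]^3$ as a cocompact lattice. By the next theorem, the compact fivefold $X/\Gamma$ has a metric of semipositive Griffiths curvature. Its fundamental group has exponential growth.
\end{example}

\begin{theorem}\label{thm:main}
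For a compact connected complex manifold $M$ the following are equivalent.
\begin{enumerate}
\item[(i)] $M$ admits a Hermitian metric $g_0$ of semipositive Griffiths curvature.
\item[(ii)] $M\cong X/\Gamma$, where $X=(V\times S\times G)/R$ is a model and $\Gamma\subset GK$ acts freely and properly discontinuously, for some compact group $K$ of biholomorphisms of $X$ normalizing $G$.
\end{enumerate}
Given $g_0$, one can take $X$ to be the universal cover and $G$ to be the group of Theorem~\ref{thm:U}. This group is unimodular and acts cocompactly. A finite index subgroup of $\Gamma$ is then induced by maps of the form~\eqref{eq:std}, with $(u,\sigma,\theta)$ in a compact group.
\end{theorem}
\begin{proof}
Assume (i). By Proposition~\ref{prop:triv}, the universal cover is $\mc P/R=(V\times S\times G)/R$. Condition (M1) holds because $\mc P\to X$ is a principal bundle, and (M2) is Proposition~\ref{prop:M2}. Theorem~\ref{thm:cocpt} gives the assertions about $G$ and the inclusion $\Gamma\subset GK$. The subgroup $\Gamma\cap GK^0$ has finite index, and it has the stated form by Proposition~\ref{prop:triv}.

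Assume (ii). We use a twisted form of the submersion metrics of~\cite{DPS,U2}. Trivialize $T_S$ by left translations and $T_G$ by right translations. The pullback of $T_X$ to $V\times S\times G$ is then an $(R\times G)$-equivariant quotient of $T_V\oplus\mf a$. The group $\C^r$ acts trivially on $\mf a$, since its image is central. By (M2), it suffices to find invariant semipositive metrics on $T_V$ and on the trivial bundles with fibers $W\otimes\C_\lambda$.

Define a smooth positive function $\nu_i$ on $V_i$ by $\sum_j|z_{ij}|^2\nu_i^{-2w_{ij}}=1$. Then $\nu_i(t\cdot z)=|e^{t_i}|\nu_i(z)$. The function $\log\nu_i$ is convex in the variables $\log|z_{ij}|$, hence plurisubharmonic. So
\[
\sum_{i,j}\nu_i^{-2w_{ij}}|dz_{ij}|^2
\]
is an invariant semipositive metric on $T_V$. Next, let $e_j$ be a vector in a representation of $S$ on which $P$ acts by $-\varpi_j$. For $\lambda=\sum\lambda_j\varpi_j$ with $\lambda_j\ge0$, the formula
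\[
|v|_s^2=|sv|^2\prod_j|se_j|^{-2\lambda_j}
\]
defines an invariant semipositive metric on $S\times(W\otimes\C_\lambda)$.

Thus $X$ has a $G$-invariant semipositive metric. Average the corresponding plurisubharmonic function $H$ on $T_X^*$ over $K$. Since $K$ normalizes $G$, the result defines a $GK$-invariant semipositive metric, and this metric descends to $M$.
\end{proof}

\begin{corollary}
Let $(M,g_0)$ be a compact connected Hermitian manifold of semipositive Griffiths curvature.
\begin{enumerate}
\item[(a)] A connected complex Lie group acts holomorphically on the universal cover of $M$ with finitely many orbits.
\item[(b)] If some Chern number of $M$ is nonzero, for instance if $M$ is Fano, then $M$ is a flag manifold.
\item[(c)] If $M$ is a flag manifold with no projective space as a factor, then the inverse metric is $\sum h^{a\bar b}\sigma_a\otimes\overline{\sigma_b}$, where $(\sigma_a)$ is a basis of $H^0(M,T_M)$ and $(h^{a\bar b})$ is a constant Hermitian matrix.
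\end{enumerate}
\end{corollary}
\begin{proof}
For (a), take the product of $S$, $G$ and the diagonal torus of $V$.

For (b), note that $\F_G$ descends to a subbundle of $T_M$ with a flat connection, and that its normal bundle has a basic connection. So all Chern numbers vanish unless $G$ is trivial. In that case (M1) forces the weights of each $V_i$ to be equal, so $X=\prod\C P^{n_i}\times S/P$. The group $\Gamma$ is then trivial, because $\chi(X,\OO)=1$.

In (c) we have $r=0$ and $N=M$. Formula~\eqref{eq:lift} gives the assertion for $g(t)$ when $t>0$, and we let $t\to0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bl} Z.~B\l ocki, \emph{On the uniform estimate in the Calabi--Yau theorem, II}, Sci. China Math. 54 (2011).
\bibitem{Bony} J.-M.~Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier 19 (1969).
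\bibitem{Boo} W.~Boothby, \emph{Hermitian manifolds with zero curvature}, Michigan Math. J. 5 (1958).
\bibitem{Ca} E.~Calabi, \emph{Isometric imbedding of complex manifolds}, Ann. of Math. 58 (1953).
\bibitem{DPS} J.-P.~Demailly, T.~Peternell, M.~Schneider, \emph{Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. 3 (1994).
\bibitem{EK} A.~El Kacimi-Alaoui, \emph{Op\'erateurs transversalement elliptiques sur un feuilletage riemannien et applications}, Compositio Math. 73 (1990).
\bibitem{Fr} A.~Friedman, \emph{On the regularity of the solutions of nonlinear elliptic and parabolic systems of partial differential equations}, J. Math. Mech. 7 (1958).
\bibitem{GHV} W.~Greub, S.~Halperin, R.~Vanstone, \emph{Connections, Curvature, and Cohomology}, vol.~III, Academic Press, 1976.
\bibitem{Gu} V.~Guillemin, \emph{Infinite dimensional primitive Lie algebras}, J. Differential Geom. 4 (1970).
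\bibitem{HS} A.~Haefliger, \'E.~Salem, \emph{Riemannian foliations on simply connected manifolds and actions of tori on orbifolds}, Illinois J. Math. 34 (1990).
\bibitem{HeSun} W.~He, S.~Sun, \emph{Frankel conjecture and Sasaki geometry}, Adv. Math. 291 (2016).
\bibitem{Heb} J.~Hebda, \emph{Curvature and focal points in Riemannian foliations}, Indiana Univ. Math. J. 35 (1986).
\bibitem{Ho} G.~Hochschild, \emph{The Structure of Lie Groups}, Holden-Day, 1965.
\bibitem{HSW} A.~Howard, B.~Smyth, H.~Wu, \emph{On compact K\"ahler manifolds of nonnegative bisectional curvature, I}, Acta Math. 147 (1981).
\bibitem{JL} Tianshu Jiang, Jiayu Li, \emph{Homogeneity of convex rationally connected varieties}, arXiv:2612.40929.
\bibitem{Ko} J.~Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. 123 (1986).
\bibitem{LZ} Chi Li, Zhengyi Zhou, \emph{Minimal log discrepancy and orbifold curves}, arXiv:2502.11847.
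\bibitem{Li} Jiangtao Li, \emph{Compact Vaisman and l.c.K. manifolds with nonnegative bisectional curvature}, arXiv:2609.25880.
\bibitem{LN} J.-J.~Loeb, M.~Nicolau, \emph{Holomorphic flows and complex structures on products of odd-dimensional spheres}, Math. Ann. 306 (1996).
\bibitem{Mok} N.~Mok, \emph{The uniformization theorem for compact K\"ahler manifolds of nonnegative holomorphic bisectional curvature}, J. Differential Geom. 27 (1988).
\bibitem{Mol} P.~Molino, \emph{Riemannian Foliations}, Progr. Math. 73, Birkh\"auser, 1988.
\bibitem{Mori} S.~Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. 110 (1979).
\bibitem{Mos} G.~D.~Mostow, \emph{Fully reducible subgroups of algebraic groups}, Amer. J. Math. 78 (1956).
\bibitem{Na} T.~Nagano, \emph{Linear differential systems with singularities and an application to transitive Lie algebras}, J. Math. Soc. Japan 18 (1966).
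\bibitem{SY} Y.-T.~Siu, S.-T.~Yau, \emph{Compact K\"ahler manifolds of positive bisectional curvature}, Invent. Math. 59 (1980).
\bibitem{Ti} J.~Tits, \emph{Espaces homog\`enes complexes compacts}, Comment. Math. Helv. 37 (1962).
\bibitem{U1} Y.~Ustinovskiy, \emph{The Hermitian curvature flow on manifolds with non-negative Griffiths curvature}, Amer. J. Math. 141 (2019); arXiv:1604.04813.
\bibitem{U2} Y.~Ustinovskiy, \emph{Hermitian curvature flow on complex homogeneous manifolds}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 21 (2020).
\bibitem{U3} Y.~Ustinovskiy, \emph{On the structure of Hermitian manifolds with semipositive Griffiths curvature}, Trans. Amer. Math. Soc. 373 (2020); arXiv:1904.06810.
\bibitem{Yang} X.~Yang, \emph{Big vector bundles and complex manifolds with semi-positive tangent bundles}, Math. Ann. 367 (2017); arXiv:1412.5156.
\bibitem{Yau} S.-T.~Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).
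\end{thebibliography}
\end{document}
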